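\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate,esint}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[Gradient continuity for degenerate convex flows]{Gradient Continuity for Degenerate Convex Flows:\\ Linked Slopes, Contact Subspaces, and H\"older Estimates}
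\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions with bounded gradient of $\partial_tu=\DIV\nabla F(\nabla u)$ in any dimension, where $F$ is convex and $D^2F$ may degenerate. For $C^4$ integrands of finite type, we show that a discontinuity of $\nabla u$ requires four affinely independent slopes whose Hessian kernels satisfy an explicit pairwise condition. This regularity criterion does not restrict the shape or the size of the degeneracy set.

We deduce that $\nabla u$ is H\"older continuous whenever $F$ is real analytic, strictly convex, and $\rank D^2F\ge n-1$. We also prove that $\nabla u$ is continuous for every strictly convex, rotationally invariant $F\in C^2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Objectives}
Let $F:\R^n\to\R$, $n\ge2$, be strictly convex. The gradient flow of $\int F(\nabla u)\,dx$ is
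\begin{equation}\label{eq:main}
\partial_tu=\DIV\nabla F(\nabla u)\quad\text{in an open set }U\subset\R^n\times\R,
\end{equation}
and its stationary Lipschitz solutions are the Lipschitz minimizers of this integral. If $F$ is smooth and $D^2F>0$, a bounded gradient is H\"older continuous by the theorem of De Giorgi and Nash. The degenerate form of Hilbert's nineteenth problem asks when the gradient stays continuous once $D^2F$ is allowed to have a kernel; see \cite[Sections 5--7]{Mo22}.

For $n\ge3$, the general methods in the literature give no information inside the convex hull of the degeneracy set. To our knowledge, the question has been open even for the polynomial
\begin{equation}\label{eq:example}
F(\xi)=\tfrac12|\xi|^2-\tfrac16|\xi|^4+\tfrac1{30}|\xi|^6,
\end{equation}
whose Hessian loses one eigenvalue on the unit sphere. We settle it, for the flow and in all dimensions, for every analytic integrand that loses at most one eigenvalue at each point. The proof goes through a criterion that also applies to kernels of higher dimension.

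\subsection{Historical remarks}
The model case of a single degenerate slope is the $p$-Laplacian. It was treated by Ural'tseva \cite{Ur68} in the stationary setting and by DiBenedetto and Friedman \cite{DF85} for the flow. For integrands that degenerate on a whole ball or convex body, the gradient is continuous as long as it stays outside that body; see \cite{SV10,CF14}, and \cite{BDGP24} for a parabolic result.

Much more is known about stationary solutions in the plane. De Silva and Savin \cite{DS10} proved $C^1$ regularity for large classes of strictly convex integrands, and their results were extended in \cite{LL24,Ll24}. Radial integrands that degenerate on circles were handled by Lacombe \cite{La26} and by Lamy and Tione \cite{LT26}. These arguments are two-dimensional.

In higher dimensions, Mooney \cite{Mo20} proved that Lipschitz minimizers are $C^1$ if the degeneracy set is finite and lies in a two-dimensional plane. He also constructed a singular Lipschitz minimizer in $\R^4$ for a uniformly convex integrand that fails to be $C^2$ on a torus. Thus strict convexity alone is not enough. Gradient continuity for orthotropic functionals, whose degeneracy set is a union of coordinate hyperplanes, was obtained very recently in \cite{O1,O2}.

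\subsection{Main results}
We call $F$ \emph{admissible} if it satisfies one of the following conditions.
\begin{enumerate}[(A)]
\item $F\in C^4(\R^n)$ is of \emph{finite type}: for every ball $B$ there are $c>0$ and $m\ge2$ such that
\begin{equation}\label{eq:type}
(\nabla F(\xi)-\nabla F(\eta))\cdot(\xi-\eta)\ge c|\xi-\eta|^m\quad\text{for }\xi,\eta\in B.
\end{equation}
\item $F\in C^2(\R^n)$ is strictly convex and $F(\xi)=G(|\xi|)$.
\end{enumerate}
Every real analytic, strictly convex $F$ satisfies (A). Indeed, the left-hand side of \eqref{eq:type} is then analytic and vanishes only on the diagonal, so the {\L}ojasiewicz inequality applies.

A \emph{solution} of \eqref{eq:main} is a continuous distributional solution with $\nabla u\in L^\infty_{\rm loc}(U)$. Here and below, $\nabla$ is the spatial gradient. We write
\[
N(\xi):=\ker D^2F(\xi),\qquad R(\xi):=N(\xi)^\perp .
\]

\begin{definition}
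Two distinct slopes $\xi,\eta\in\R^n$ are \emph{linked} if $N(\xi)$ and $N(\eta)$ are nontrivial and
\[
\xi-\eta\in N(\xi)+N(\eta),\qquad \dim\big(N(\xi)+N(\eta)\big)\ge3 .
\]
\end{definition}

The first theorem describes what an integrand must contain in order to support a singularity.

\begin{theorem}\label{thm:linked}
Let $F$ be admissible and let $u$ be a solution of \eqref{eq:main}. If $\nabla u$ has no continuous representative, then its essential range contains four affinely independent, pairwise linked slopes.
\end{theorem}

Such a configuration is often easy to exclude.

\begin{corollary}\label{cor:cont}
Let $F$ be admissible. Every solution of \eqref{eq:main} has a continuous gradient in each of the following cases:
\begin{enumerate}[\textup{(}i\textup{)}]
\item the set $\{\xi:\dim N(\xi)\ge2\}$ is contained in a straight line;
\item all the kernels $N(\xi)$ lie in one two-dimensional subspace;
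\item the set $\{\xi:N(\xi)\ne\{0\}\}$ is contained in a two-dimensional affine plane;
\item $F$ satisfies \textup{(B)}.
\end{enumerate}
\end{corollary}

When at most one eigenvalue is lost at each point, continuity improves to H\"older continuity.

\begin{theorem}\label{thm:holder}
Let $F\in C^\infty(\R^n)$ be of finite type, for instance real analytic and strictly convex, and let $\rank D^2F\ge n-1$ everywhere. If $u$ is a solution of \eqref{eq:main} with $|\nabla u|\le L$, then $\nabla u\in C^{\alpha,\alpha/2}_{\rm loc}(U)$ for some $\alpha=\alpha(n,F,L)>0$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:holder} covers \eqref{eq:example}. Theorem~\ref{thm:linked} also handles large kernels that are transversal to the degeneracy set. For example, $F(\xi',\xi'')=|\xi'|^2+|\xi''|^4$ has no linked slopes, whatever the dimensions of the two factors. All three statements apply to Lipschitz minimizers, viewed as stationary solutions.
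\end{remark}

\begin{remark}
As in \cite{DS10,Mo20}, boundedness of the gradient is a hypothesis. The example of \cite{Mo20} shows that some smoothness of $F$ is needed. We do not claim that $C^4$ or \eqref{eq:type} is optimal, nor that four linked slopes always produce a singular solution.
\end{remark}

\subsection{Methods}
The integrand has no homogeneity, and we use no monotonicity formula. In particular, blow-ups at a singular point are not known to be self-similar. The proof has three steps.

\medskip
\noindent\textbf{From flatness to continuity.}
Section~\ref{sec:flat} shows that a gradient close to a constant in the mean is uniformly close to it, even if that constant is a degenerate slope. We use De Giorgi's iteration, with cutoffs in the gradient variable that are controlled by the degenerate energy. It follows that the singular set is too small to contain a subspace of codimension two during a time interval.

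\medskip
\noindent\textbf{Propagation of outer slopes.}
The use of convex functions of $\nabla u$ as subsolutions is classical; see \cite{CF14,Mo20} for degenerate equations. In Section~\ref{sec:prop} we concentrate such subsolutions at an extreme slope $\xi$ of a blow-up, and normalize them by their mass rather than their size. The limit is a measure whose mollifications have subcaloric logarithms along $R(\xi)$. Its support therefore contains a whole translate of $R(\xi)$. This replaces the weak Harnack inequality, and Theorem~\ref{thm:linked} follows in Section~\ref{sec:linked} by intersecting two such subspaces. We borrow Ole\u{\i}nik's inequality for nonnegative matrices \cite[Section 3.2]{StV79}, and the device of working with a dilation-invariant family of blow-ups, familiar from fractal geometry \cite{Fu08}.

\medskip
\noindent\textbf{Rescaling the integrand.}
In Section~\ref{sec:holder} we normalize $F$ by its sections, as is customary for convex functions of finite type \cite{BNW88}. The limits are polynomials, to which Theorem~\ref{thm:linked} applies. An intrinsic scaling iteration in the spirit of \cite{DF85} then gives Theorem~\ref{thm:holder}. Intrinsic ellipsoids are also used in \cite{O1}.

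\section{Preliminaries}\label{sec:pre}

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$, and let $Q_r=Q_r(0)$. The dilations
\[
u_{(r)}(x,t):=r^{-1}u(rx,r^2t)
\]
preserve \eqref{eq:main} and gradient bounds. Our statements are local. In Sections~\ref{sec:pre}--\ref{sec:linked} we therefore fix an admissible $F$ and a number $L$, and all solutions are understood to satisfy $|\nabla u|\le L$.

\subsection{Normalization of the integrand}\label{ssec:norm}
Let $\chi_0\in C_c^\infty(B_{L+2})$ be radial and equal to $1$ on $B_{L+1}$. Let $\phi(\xi)=\int_0^{|\xi|}s\vartheta(s)\,ds$, where $\vartheta$ is smooth and nondecreasing, $\vartheta=0$ on $[0,L]$, and $\vartheta=1$ on $[L+1,\infty)$. We replace $F$ by $\chi_0F+M\phi$, with $M\ge1$ so large that this function is uniformly convex outside $B_{L+1}$. Nothing changes on $\overline B_L$.

Admissibility is preserved. For \eqref{eq:type}, note that every segment has a subsegment of a third of its length lying either in $\overline B_{L+1}$ or outside $B_{L+1}$. In case (A), inequality \eqref{eq:type} now holds with fixed $c,m$ whenever $|\xi-\eta|\le1$.

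For $0<\eps\le1$, let $F_\eps$ be the sum of $\eps|\xi|^2/2$ and a radial mollification of $F$ at scale $\eps$. Put $F_0=F$. Then $F_\eps\to F$ in $C^2_{\rm loc}$, and for some $\Lambda$ independent of $\eps$,
\begin{equation}\label{eq:norm}
0\le D^2F_\eps\le\Lambda I,\qquad \nabla F_\eps(\xi)=(M+\eps)\xi\quad\text{for }|\xi|\ge L+3 .
\end{equation}
In case (A) we have in addition
\begin{equation}\label{eq:normA}
|D^4F_\eps|\le\Lambda,\qquad|\nabla F_\eps(\xi)-\nabla F_\eps(\eta)|\ge\Lambda^{-1}\min\{|\xi-\eta|,1\}^{m-1}.
\end{equation}
In that case, the constants in Lemmas~\ref{lem:approx} and~\ref{lem:compact} and in Proposition~\ref{prop:flat} depend on $F$ only through $M$, $\Lambda$ and $m$. In case (B) we write $F_\eps(\xi)=G_\eps(|\xi|)$.

\subsection{Approximation and compactness}
If $\nabla v$ is bounded and $\partial_tv$ is the divergence of a bounded field, then $v$ is locally $\frac12$-H\"older continuous in time, with a bound depending only on these two norms. This follows by comparing $v$ with its spatial mollifications.

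\begin{lemma}\label{lem:approx}
There is $L'\ge L$ with the following property. For every solution $u$ in $Q_{2r}$ there are smooth solutions $u_\eps$ of
\begin{equation}\label{eq:reg}
\partial_tv=\DIV\nabla F_\eps(\nabla v)
\end{equation}
in $Q_r$ such that $|\nabla u_\eps|\le L'$, $u_\eps\to u$ uniformly, and $\nabla u_\eps\to\nabla u$ in $L^2(Q_r)$.
\end{lemma}

\begin{proof}
Take $r=1$. Let $u_\eps$ solve \eqref{eq:reg} in $Q_2$ with the initial and lateral values of $u$. It exists by monotone operator theory, and it is smooth in the interior because \eqref{eq:reg} is uniformly parabolic \cite{LSU}. Testing the difference of the equations with $f=u_\eps-u$ gives
\[
\sup_t\int_{B_2}f^2+\iint_{Q_2}\big(\nabla F_\eps(\nabla u_\eps)-\nabla F_\eps(\nabla u)\big)\cdot\nabla f\le C\eps\iint_{Q_2}|\nabla f| .
\]
By \eqref{eq:norm}, the second integrand is at least $c|\nabla f|^2-C$. Hence $\nabla f$ is bounded in $L^2$, and the left-hand side tends to zero. Where $|\nabla f|\ge\delta$, strict convexity of $F$ bounds the same integrand below by some $c(\delta)>0$ for small $\eps$. Thus $\nabla f\to0$ in measure.

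By \eqref{eq:norm} again, $(|\nabla u_\eps|-L-3)_+$ is a subsolution of $\partial_t-(M+\eps)\Delta$. Its $L^2$ bound gives $|\nabla u_\eps|\le L'$ in $Q_{3/2}$. Equicontinuity and bounded convergence finish the proof.
\end{proof}

An \emph{approximate solution} is a smooth solution $v$ of \eqref{eq:reg} with $|\nabla v|\le L'$. For such $v$ we set
\[
A:=D^2F_\eps(\nabla v),\qquad\cL:=\partial_t-\DIV(A\nabla\,\cdot\,),\qquad\cE:=\sum_{k=1}^nA\nabla\partial_kv\cdot\nabla\partial_kv .
\]
Differentiating \eqref{eq:reg}, and using $A^2\le\Lambda A$, we obtain
\begin{equation}\label{eq:basic}
\cL\,\partial_kv=0,\qquad\cL|\nabla v-\xi|^2=-2\cE\quad(\xi\in\R^n),\qquad
|\nabla(\nabla F_\eps(\nabla v))|^2+|\partial_tv|^2\le C\cE .
\end{equation}
In case (B), put $s=|\nabla v|$, $\nu=\nabla v/s$ and $P=I-\nu\otimes\nu$. Where $s>0$,
\begin{equation}\label{eq:radial}
A=\frac{G_\eps'(s)}sP+G_\eps''(s)\,\nu\otimes\nu,\qquad
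\cE\ge\frac{G_\eps'(s)}s|PD^2v|^2=sG_\eps'(s)|\nabla\nu|^2 .
\end{equation}

The usual Caccioppoli inequality needs no lower ellipticity bound. Let $\partial_tf=\DIV(\bar A\nabla f)$, where $f,\nabla f\in L^2_{\rm loc}$ and $\bar A$ is symmetric and measurable with $0\le\bar A\le\Lambda I$. Then, for $g=(f-k)_+$ and every smooth compactly supported $\zeta$,
\begin{equation}\label{eq:cacc}
\esssup_t\int g^2\zeta^2+\iint\zeta^2\bar A\nabla g\cdot\nabla g\le C\iint g^2\big(|\nabla\zeta|^2+|\zeta\partial_t\zeta|\big).
\end{equation}

\begin{lemma}\label{lem:compact}
If $u$ is a solution in $Q_{4r}$ and $\sigma=\nabla F(\nabla u)$, then $\iint_{Q_r}|\nabla\sigma|^2\le Cr^n$.

Every locally bounded sequence of solutions has a subsequence that converges locally uniformly to a solution, with convergence of the gradients in $L^1_{\rm loc}$. In case (A), the integrands may vary along the sequence, provided that they converge in $C^1_{\rm loc}$ and satisfy \eqref{eq:norm}--\eqref{eq:normA} uniformly.
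\end{lemma}

\begin{proof}
Apply \eqref{eq:cacc} to $\pm\partial_ku_\eps$, use \eqref{eq:basic}, and let $\eps\to0$. This proves the first assertion.

For a sequence $u_i$, equicontinuity gives a locally uniformly convergent subsequence. By the first assertion, $\sigma_i(x+h,t)-\sigma_i(x,t)\to0$ in $L^2_{\rm loc}$ as $h\to0$, uniformly in $i$. The inverses of the maps $\nabla F|_{\overline B_L}$ have a common modulus of continuity, so the same holds for $\nabla u_i$. Hence $\nabla u_i$ is close in $L^1_{\rm loc}$ to its spatial mollifications, uniformly in $i$. At each fixed scale these mollifications converge as $i\to\infty$. So the gradients converge in $L^1_{\rm loc}$, and the equation passes to the limit.
\end{proof}

\subsection{The divergence of the coefficients}
The energy $\cE$ does not control $D^2v$. The next lemma shows that it does control what we need for an integration by parts.

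\begin{lemma}\label{lem:coeff}
Fix $\xi\in\overline B_L$ and put $A_0=D^2F(\xi)$. For small $\eps$ there are smooth symmetric matrix fields $a_\eps$ and nonnegative functions $\kappa_\eps$ on $\R^n$, bounded uniformly in $\eps$, such that
\[
a_\eps(\eta)\to A_0\quad\text{and}\quad\kappa_\eps(\eta)\to0\qquad\text{as }(\eta,\eps)\to(\xi,0),
\]
and every approximate solution satisfies
\[
|\DIV a_\eps(\nabla v)|^2\le C\cE,\qquad|(A-a_\eps(\nabla v))b|^2\le\kappa_\eps(\nabla v)\,Ab\cdot b\quad\text{for all }b\in\R^n .
\]
\end{lemma}

\begin{proof}
In case (A) take $a_\eps=D^2F_\eps$ and $\kappa_\eps=0$. The bound on the divergence is Ole\u{\i}nik's inequality, whose proof we recall. At a given point choose coordinates in which $A$ is diagonal, with entries $\lambda_i$. A nonnegative function $f$ on $\R^n$ satisfies $|\nabla f|^2\le2\|D^2f\|_\infty f$. Apply this to $f=D^2F_\eps\,(e_i\pm e_j)\cdot(e_i\pm e_j)$. By \eqref{eq:normA} we get $|\partial_{ijk}F_\eps(\nabla v)|^2\le C(\lambda_i+\lambda_j)$. Therefore
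\[
|(\DIV A)_k|^2=\Big|\sum_{i,j}\partial_{ijk}F_\eps(\nabla v)\,\partial_{ij}v\Big|^2\le C\sum_{i,j}\lambda_i|\partial_{ij}v|^2=C\cE .
\]

In case (B), let $\beta$ be a smooth cutoff supported in a small ball around $\xi$, with $\beta(\xi)=1$. There are three possibilities.

If $A_0=0$, take $a_\eps=0$ and $\kappa_\eps=|D^2F_\eps|$.

If $A_0$ is invertible, take $a_\eps=\beta A_0$. On $\supp\beta$ we have $D^2F_\eps\ge cI$, so $|D^2v|^2\le C\cE$ at the relevant points. We may take $\kappa_\eps=C|D^2F_\eps-a_\eps|^2$ on $\supp\beta$ and $\kappa_\eps=\Lambda$ elsewhere.

Otherwise $\xi\ne0$, $G''(|\xi|)=0$ and $\lambda:=G'(|\xi|)/|\xi|>0$. Take $a_\eps(\eta)=\lambda\beta(\eta)(I-\eta\otimes\eta/|\eta|^2)$. Where $\nabla v\in\supp\beta$, \eqref{eq:radial} gives
\[
|\DIV a_\eps(\nabla v)|\le C(|PD^2v|+|\nabla\nu|)\le C\cE^{1/2}.
\]
The second inequality holds with
\[
\kappa_\eps(\eta)=G_\eps''(|\eta|)+\frac{|\eta|}{G_\eps'(|\eta|)}\Big(\frac{G_\eps'(|\eta|)}{|\eta|}-\lambda\beta(\eta)\Big)^2
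\]
on $\supp\beta$, and with $\kappa_\eps=\Lambda$ elsewhere.
\end{proof}

\section{Flat solutions have small gradient oscillation}\label{sec:flat}

The aim of this section is a small perturbation theorem that is valid at every slope. We first choose the level sets for the iteration.

\begin{lemma}\label{lem:sets}
Let $\xi\in\overline B_L$ and $0<\delta\le1$. There are $\tau_0,c,C,p>0$ and increasing compact convex sets $K_\tau\subset\overline B_\delta(\xi)$, $0\le\tau\le\tau_0$, with $\xi$ interior to $K_0$, such that the following holds for $\tau<\tau'$ and all small $\eps$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $\dist(K_\tau,\R^n\setminus K_{\tau'})\ge c(\tau'-\tau)$.
\item There is a Lipschitz function $\chi:\R^n\to[0,1]$, equal to $0$ on $K_\tau$ and to $1$ outside $K_{\tau'}$, such that every approximate solution satisfies $|\nabla(\chi(\nabla v))|\le C(\tau'-\tau)^{-p}\cE^{1/2}$ almost everywhere.
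\end{enumerate}
The smallness required of $\eps$ does not depend on $\tau$ and $\tau'$.
\end{lemma}

\begin{proof}
In case (A) take $\tau_0=\delta/2$, $K_\tau=\overline B_{\delta/2+\tau}(\xi)$, and
\[
\chi(\eta)=\min\big\{1,\ \Lambda(\tau'-\tau)^{1-m}\dist\big(\nabla F_\eps(\eta),\nabla F_\eps(K_\tau)\big)\big\}.
\]
The assertions follow from \eqref{eq:normA} and \eqref{eq:basic}.

In case (B) the open set $\{G''>0\}$ is dense, by strict convexity. Suppose that $\xi\ne0$, and put $e=\xi/|\xi|$. Choose $0<s_-<|\xi|<s_+$ in this set and close to $|\xi|$. Then choose $\tau_0$ small and define, for $\eta\ne0$,
\[
\varrho(\eta)=\max\Big\{|\eta|-s_+,\ \ s_--e\cdot\eta,\ \ 1-\tau_0-\frac{e\cdot\eta}{|\eta|}\Big\},\qquad K_\tau=\{\varrho\le\tau\}.
\]
Each $K_\tau$ is the intersection of a ball, a half-space and a convex cone, and it lies in $\overline B_\delta(\xi)\setminus\{0\}$. Moreover $\varrho(\xi)<0$. Since $\varrho$ is Lipschitz near $K_{\tau_0}$, (i) holds.

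Consider a point where $0<\varrho(\nabla v)\le\tau_0$. If the maximum is attained by one of the first two entries, then $|\nabla v|$ is within $C\tau_0$ of $s_+$ or $s_-$. Hence $A\ge cI$ and $|D^2v|^2\le C\cE$ there. The gradient of the third entry is bounded by $|\nabla\nu|\le C\cE^{1/2}$, by \eqref{eq:radial}. Thus $\chi=\min\{1,(\varrho-\tau)_+/(\tau'-\tau)\}$, with $\chi(0)=1$, satisfies (ii). If $\xi=0$, the same argument applies with $\varrho(\eta)=|\eta|-s_+$.
\end{proof}

\begin{proposition}\label{prop:flat}
For $\xi\in\overline B_L$ and $\delta>0$ there is $\gamma=\gamma(\xi,\delta)>0$ with the following property. Let $v$ be a solution in $Q_r(z)$, or an approximate solution there with $\eps\le\gamma$. If
\[
\fint_{Q_r(z)}|\nabla v-\xi|<\gamma,
\]
then $|\nabla v-\xi|\le\delta$ almost everywhere in $Q_{r/4}(z)$.
\end{proposition}

\begin{proof}
We may assume $\delta\le1$. By scaling and Lemma~\ref{lem:approx}, it suffices to treat an approximate solution in $Q_1$ and to obtain the conclusion in $Q_{1/2}$. Set
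\[
\tau_j=\tau_0(1-2^{-j}),\qquad r_j=\tfrac12+2^{-j-1},\qquad E_j=Q_{r_j}\cap\{\nabla v\notin K_{\tau_j}\},
\]
and let $E_j(t)$ denote the time slices of $E_j$.

For a unit vector $e$ put $g_e=(\partial_ev-\max_{\eta\in K_{\tau_j}}e\cdot\eta)_+$. This function is bounded, and in $Q_{r_j}$ it vanishes outside $E_j$. By \eqref{eq:cacc},
\begin{equation}\label{eq:dir}
\sup_{|t|<r_{j+1}^2}\int_{B_{r_{j+1}}}g_e^2+\iint_{Q_{r_{j+1}}\cap\{g_e>0\}}A\nabla\partial_ev\cdot\nabla\partial_ev\le C4^j|E_j| .
\end{equation}
At a point of $E_{j+1}$ we have $\dist(\nabla v,K_{\tau_j})\ge c2^{-j}$. By convexity of $K_{\tau_j}$, it follows that $g_e\ge c2^{-j}$ for all $e$ in some spherical cap of radius $c2^{-j}$. The integral of a nonnegative quadratic form over such a cap is at least $c2^{-j(n+1)}$ times its trace. The form $e\mapsto A\nabla\partial_ev\cdot\nabla\partial_ev$ has trace $\cE$. Integrating \eqref{eq:dir} over the unit sphere therefore gives
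\begin{equation}\label{eq:step}
\sup_t|E_{j+1}(t)|+\iint_{E_{j+1}}\cE\le C^{j+1}|E_j| .
\end{equation}

Take $\chi$ from Lemma~\ref{lem:sets} for the pair $\tau_{j+1}<\tau_{j+2}$. Let $f$ be the product of $\chi(\nabla v)$ and a standard cutoff between $B_{r_{j+2}}$ and $B_{r_{j+1}}$. For $|t|<r_{j+2}^2$ we have $f=1$ on $E_{j+2}(t)$, and $|\nabla f|\le C^{j+1}(1+\cE)\mathbf 1_{E_{j+1}}$ almost everywhere. The Sobolev inequality in $W^{1,1}(\R^n)$ yields
\[
|E_{j+2}(t)|\le C|E_{j+1}(t)|^{1/n}\int|\nabla f(\cdot,t)| .
\]
Integrating in time and using \eqref{eq:step}, we arrive at
\[
|E_{j+2}|\le C^{j+1}|E_j|^{1+1/n}.
\]
Since $\xi$ is interior to $K_0$, we have $|E_0|\le C\gamma$. For small $\gamma$ the recursion gives $|E_{2j}|\to0$. Hence $\nabla v\in K_{\tau_0}\subset\overline B_\delta(\xi)$ in $Q_{1/2}$.
\end{proof}

We call $z$ a \emph{regular point} of a solution $u$ if $\liminf_{r\to0}\fint_{Q_r(z)}|\nabla u-\xi|=0$ for some $\xi$. By Proposition~\ref{prop:flat}, $\nabla u$ then has the essential limit $\xi$ at $z$, which we denote by $\nabla u(z)$. The other points are \emph{singular}. If all points are regular, then $\nabla u$ is continuous.

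\begin{lemma}\label{lem:small}
The singular set of a solution in $\R^{n+1}$ contains no set $W\times(-\infty,0)$ with $W$ a subspace of dimension at least $n-2$.
\end{lemma}

\begin{proof}
Suppose that $r^{-n}\iint_{Q_r(z)}|\nabla\sigma|^2\to0$ as $r\to0$. By Lemma~\ref{lem:compact}, a sequence of dilations about $z$ converges to a solution $v$ for which $\nabla F(\nabla v)$ does not depend on $x$. Then $\nabla v$ does not depend on $x$, and $\partial_tv=0$. So $\nabla v$ is constant, and $z$ is regular.

Since $|\nabla\sigma|^2\in L^1_{\rm loc}$, the standard density theorem now shows that the singular set has zero $n$-dimensional Hausdorff measure in the parabolic metric. For $W\times(-\infty,0)$ this measure is positive, because $\dim W+2\ge n$.
\end{proof}

\section{Outer slopes propagate along subspaces}\label{sec:prop}

In this section and the next, $u$ is a solution with a singular point at the origin, and $u(0)=0$. We show that, in suitable blow-ups, certain extreme slopes $\xi$ persist along all of $R(\xi)$.

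\subsection{A minimal family of blow-ups}
The locally uniform limits of $u_{(r)}$ along sequences $r\to0$ form a nonempty, compact, dilation-invariant set of solutions in $\R^{n+1}$. By Lemma~\ref{lem:compact}, convergence in this set implies convergence of the gradients in $L^1_{\rm loc}$.

Since the origin is singular, $\inf_\xi\fint_{Q_r}|\nabla u-\xi|$ is bounded below by a positive constant for small $r$. Each limit satisfies the same bound for all $r>0$. Hence each limit is singular at the origin.

By Zorn's lemma, this set has a minimal nonempty, closed, dilation-invariant subset $\cM$. Consequently,
\begin{equation}\label{eq:minimal}
\text{a closed, dilation-invariant property that holds for one $v\in\cM$ holds for all $v\in\cM$.}
\end{equation}
For a compact set $K$, the condition that $\nabla v\in K$ almost everywhere is such a property. So the gradients of all members of $\cM$ have the same essential range $\cS\subset\overline B_L$. It is contained in the essential range of $\nabla u$.

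We say that $\xi\in\cS$ is an \emph{outer slope} if it is the unique point of $\cS$ farthest from some $\xi^*\in\R^n$.

\begin{lemma}\label{lem:outer}
The outer slopes have the same affine hull as $\cS$.
\end{lemma}

\begin{proof}
A point $\xi\in\cS$ farthest from a point $b$ is the unique farthest point from $2b-\xi$. So it is an outer slope. Suppose that the affine hull $V$ of the outer slopes misses some $\eta_0\in\cS$. Choose a unit vector $e$ such that $\eta\mapsto e\cdot\eta$ is constant on $V$ and strictly larger at $\eta_0$. For large $k$, the point $\eta_0$ is farther from $-ke$ than every point of $\cS\cap V$. This produces an outer slope outside $V$, a contradiction.
\end{proof}

\subsection{Contact sets}
We need a notion of attaining a slope that is stable under limits. For $v\in\cM$ and $\xi\in\cS$, let $Z_\xi(v)$ be the set of points $z$ such that
\[
\fint_{Q_r(z)}|\nabla v-\eta|\ge\gamma\big(\eta,\tfrac12|\eta-\xi|\big)\qquad\text{for all }r>0\text{ and }\eta\in\overline B_L\setminus\{\xi\}.
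\]
These sets have three properties.
\begin{enumerate}[(Z1)]
\item The relation $z\in Z_\xi(v)$ is closed in $(v,z)$, and it is preserved when $v$ and $z$ are dilated together.
\item If $z\in Z_\xi(v)$ is a regular point, then $\nabla v(z)=\xi$.
\item Let $v_i$ be approximate solutions with $\eps_i\to0$ and $\nabla v_i\to\nabla v$ in $L^1_{\rm loc}(\R^{n+1})$. If $z_i\to z$ and $\nabla v_i(z_i)\to\xi$, then $z\in Z_\xi(v)$.
\end{enumerate}
The first two follow from the definition. For (Z3), suppose that the defining inequality fails for some $r$ and $\eta$. Then it also fails for $v_i$ when $i$ is large. Proposition~\ref{prop:flat} gives $|\nabla v_i(z_i)-\eta|\le\frac12|\eta-\xi|$, which is impossible.

The main result of the section is the following.

\begin{theorem}\label{thm:contact}
Let $\xi$ be an outer slope. Then every $v\in\cM$ satisfies
\begin{equation}\label{eq:contact}
R(\xi)\times(-\infty,0]\subset Z_\xi(v)\qquad\text{and}\qquad v(x,t)=\xi\cdot x\quad\text{on }R(\xi)\times(-\infty,0].
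\end{equation}
\end{theorem}

We prove it after three lemmas.

\subsection{The limit measure}
Fix an outer slope $\xi$ and a corresponding point $\xi^*$. Put
\[
A_0=D^2F(\xi),\qquad\psi(\eta)=|\eta-\xi^*|^2-|\xi-\xi^*|^2 .
\]
Then $\psi(\xi)=0$ and $\psi<0$ on $\cS\setminus\{\xi\}$.

\begin{lemma}\label{lem:weights}
There are $\bar v\in\cM$, a sequence of integers $q\to\infty$, numbers $\ell_q>0$, and approximate solutions $v_q$ in $Q_q$ with $\eps_q\to0$, such that $v_q\to\bar v$ locally uniformly, $\nabla v_q\to\nabla\bar v$ in $L^1_{\rm loc}$, and the following holds. The functions
\[
w:=\ell_q^{-1}e^{q\psi(\nabla v_q)},\qquad\cD:=\frac{A\nabla w\cdot\nabla w}{w}
\]
satisfy $\cL w\le-\cD$ and, for every fixed $r$,
\begin{equation}\label{eq:weights}
\iint_{Q_1}w\ge c,\qquad\iint_{Q_r}(w+\cD)\le C(r),\qquad\iint_{Q_r}w\big(|\nabla v_q-\xi|^2+\cE\big)\to0 .
\end{equation}
\end{lemma}

\begin{proof}
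Fix $v\in\cM$ and set
\[
\ell_q=\sup_{r>0}\fint_{Q_r}e^{q\psi(\nabla v)}\in(0,1].
\]
Since $\xi$ is in the essential range of $\nabla v$, we have $\ell_q\ge c(\delta)e^{-q\delta}$ for every $\delta>0$. Hence $\ell_q^{-1}e^{q\psi}\to0$ uniformly on compact subsets of $\cS\setminus\{\xi\}$.

Choose a dilation $\tilde v_q$ of $v$ such that $\tilde w=\ell_q^{-1}e^{q\psi(\nabla\tilde v_q)}$ has mean at least $\frac12$ on $Q_1$. By the definition of $\ell_q$, its mean on every $Q_r$ is at most $1$. It follows that $\iint_{Q_r}\tilde w|\nabla\tilde v_q-\xi|^2\to0$. Along a subsequence, $\tilde v_q\to\bar v\in\cM$.

For each $q$, Lemma~\ref{lem:approx} provides an approximate solution $v_q$ in $Q_q$ with $\eps_q\le1/q$ and $|v_q-\tilde v_q|\le1/q$. Decreasing $\eps_q$, we may assume that $\nabla v_q$, $w$ and $w|\nabla v_q-\xi|^2$ are within $1/q$ in $L^1(Q_q)$ of their counterparts for $\tilde v_q$. This proves the parts of \eqref{eq:weights} that do not involve $\cD$ or $\cE$.

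By \eqref{eq:basic} and the chain rule, $\cL w=-\cD-2qw\cE$. Test this identity with the square of a cutoff $\zeta$, and use
\begin{equation}\label{eq:flux}
|A\nabla w|^2\le\Lambda w\cD
\end{equation}
to absorb the cross term. We obtain
\[
\iint\zeta^2(\cD+qw\cE)\le C\iint w\big(|\nabla\zeta|^2+|\zeta\partial_t\zeta|\big)\le C(\zeta),
\]
which gives the remaining assertions.
\end{proof}

To keep track of the values of the solution, we add a variable $y\in\R$. Let $\omega_q=v_q-\xi\cdot x$, and let $\mu_q$ be the image of $w\,dx\,dt$ under $(x,t)\mapsto(x,t,\omega_q(x,t))$. The functions $\omega_q$ are locally uniformly bounded. By \eqref{eq:weights}, a subsequence of $\mu_q$ converges weakly to a nonzero Radon measure $\mu$ on $\R^{n+2}$.

\begin{lemma}\label{lem:measure}
For every $b\in\R^n$, in the sense of distributions on $\R^{n+2}$,
\begin{equation}\label{eq:measure}
\partial_t\mu-\DIV_x(A_0\nabla_x\mu)+2A_0b\cdot\nabla_x\mu-(A_0b\cdot b)\,\mu\le0 .
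\end{equation}
\end{lemma}

\begin{proof}
For $\zeta\in C_c^\infty(\R^{n+2})$ write $[\zeta](x,t)=\zeta(x,t,\omega_q(x,t))$. By \eqref{eq:basic},
\begin{equation}\label{eq:chain}
\big|\nabla[\zeta]-[\nabla_x\zeta]\big|\le C|\nabla v_q-\xi|,\qquad\big|\partial_t[\zeta]-[\partial_t\zeta]\big|\le C\cE^{1/2}.
\end{equation}
Let $a$ and $\kappa$ be the functions of Lemma~\ref{lem:coeff}, evaluated at $\nabla v_q$. The last assertion in \eqref{eq:weights} implies
\[
\iint_{Q_r}w\big(\kappa+|a-A_0|+|A-A_0|+|\DIV a|\big)\to0 .
\]
Since $|(A-a)\nabla w|\le(\kappa w\cD)^{1/2}$, we also have $(A-a)\nabla w\to0$ in $L^1_{\rm loc}$. An integration by parts now gives
\begin{equation}\label{eq:fluxlimit}
\iint[\zeta]A\nabla w=-\iint w\big(a\nabla[\zeta]+[\zeta]\DIV a\big)+o(1)\ \longrightarrow\ -\int A_0\nabla_x\zeta\,d\mu .
\end{equation}

The inequality $A(\nabla w-wb)\cdot(\nabla w-wb)\ge0$ reads $\cD\ge2b\cdot A\nabla w-wAb\cdot b$. For $\zeta\ge0$, we therefore deduce from $\cL w\le-\cD$ that
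\[
\iint\Big(-w\,\partial_t[\zeta]+A\nabla w\cdot\nabla[\zeta]+2[\zeta]\,b\cdot A\nabla w-[\zeta]\,wAb\cdot b\Big)\le0 .
\]
By \eqref{eq:weights}, \eqref{eq:flux} and \eqref{eq:chain}, replacing $\partial_t[\zeta]$ and $\nabla[\zeta]$ with $[\partial_t\zeta]$ and $[\nabla_x\zeta]$ changes the integral by $o(1)$. Apply \eqref{eq:fluxlimit} to $\zeta$ and to each $\partial_{x_k}\zeta$. In the limit,
\[
\int\Big(-\partial_t\zeta-\DIV_x(A_0\nabla_x\zeta)-2A_0b\cdot\nabla_x\zeta-(A_0b\cdot b)\,\zeta\Big)\,d\mu\le0 ,
\]
which is \eqref{eq:measure}.
\end{proof}

\begin{lemma}\label{lem:support}
If $(x_0,t_0,y_0)\in\supp\mu$, then $(x_0+R(\xi))\times(-\infty,t_0)\times\{y_0\}\subset\supp\mu$.
\end{lemma}

\begin{proof}
Suppose that a point $(x_1,t_1,y_0)$ of this set lies outside $\supp\mu$. Let $f$ be the convolution of $\mu$ with a nonnegative mollifier of small support that is positive at the origin. Then $f(x_0,t_0,y_0)>0$, while $f=0$ near $(x_1,t_1,y_0)$.

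For $0<\delta<1$, the smooth function $f+\delta$ satisfies \eqref{eq:measure} at every point and for every $b$. Choosing $b=\nabla_xf/(f+\delta)$ at each point, we find
\[
\big(\partial_t-\DIV_x(A_0\nabla_x\,\cdot\,)\big)\log(f+\delta)\le0 .
\]
If $A_0=0$, then $x_1=x_0$ and $f$ is nonincreasing in $t$, a contradiction. Otherwise, on $(x_0+R(\xi))\times\R\times\{y_0\}$ this operator is the heat operator in suitable linear coordinates. Take a ball $B$ in $x_0+R(\xi)$ containing $x_0$ and $x_1$. On the parabolic boundary of $B\times(t_1,t_0]$ we have $\log(f+\delta)\le C$, and on a fixed open part of the bottom this function equals $\log\delta$. That part has positive caloric measure at $(x_0,t_0)$. Hence
\[
\log\big(f(x_0,t_0,y_0)+\delta\big)\le C+c\log\delta ,
\]
with $c>0$ and $C$ independent of $\delta$. Letting $\delta\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
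Let $(z,y)\in\supp\mu$. The $\mu_q$-measure of each neighborhood of this point is bounded below for large $q$, whereas $w|\nabla v_q-\xi|^2\to0$ in $L^1_{\rm loc}$. So there are $z_q\to z$ with $\omega_q(z_q)\to y$ and $\nabla v_q(z_q)\to\xi$. By (Z3) we have $z\in Z_\xi(\bar v)$. By uniform convergence, $\bar v-\xi\cdot x$ equals $y$ at $z$.

Since $\mu\ne0$, Lemma~\ref{lem:support} gives a set $(x_0+R(\xi))\times(-\infty,t_0)$ that lies in $Z_\xi(\bar v)$ and on which $\bar v=\xi\cdot x+y_0$. The dilation $\bar v_{(r)}$ has the same property with $(x_0/r,\,t_0/r^2,\,y_0/r)$ in place of $(x_0,t_0,y_0)$. Let $r\to\infty$ along a sequence for which $\bar v_{(r)}$ converges. By (Z1), the limit satisfies \eqref{eq:contact}. This property is closed and dilation-invariant, so \eqref{eq:minimal} completes the proof.
\end{proof}

\section{Singular solutions have linked slopes}\label{sec:linked}

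We keep the notation of Section~\ref{sec:prop}. Before intersecting the contact subspaces, we check that there are enough outer slopes.

\begin{lemma}\label{lem:plane}
The set $\cS$ is not contained in a two-dimensional affine plane.
\end{lemma}

\begin{proof}
Suppose that it is. After a rotation, the derivatives $\partial_kv$ with $k\ge3$ are constant for every $v\in\cM$. Fix such a $v$. By Lemma~\ref{lem:compact} we have $\partial_tv\in L^2_{\rm loc}$, and this function depends only on $(x_1,x_2,t)$.

The time difference quotients of $v$ solve linear equations to which \eqref{eq:cacc} applies, and they converge to $\partial_tv$ in $L^2_{\rm loc}$. Hence, for $k>0$,
\[
\esssup_{|t|<1}\int_{B_1}(|\partial_tv|-k)_+^2\le C\iint_{Q_2}(|\partial_tv|-k)_+^2=:\beta_k,
\]
and $\beta_k\to0$ as $k\to\infty$. Since only two space variables are involved, the corresponding integral over $B_r$ is at most $Cr^{n-2}\beta_k$ for $r<\frac12$. Therefore
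\[
r^{-n}\iint_{Q_r}|\partial_tv|^2\le C(k^2r^2+\beta_k).
\]
Letting $r\to0$ and then $k\to\infty$, we see that $\partial_tv_{(r)}\to0$ in $L^2_{\rm loc}$.

Thus some member of $\cM$ has a gradient that depends only on $(x_1,x_2)$. It is singular at the origin, and hence on all of $\{x_1=x_2=0\}\times\R$. This contradicts Lemma~\ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
The solution has a singular point, which we move to the origin. By Lemmas~\ref{lem:outer} and~\ref{lem:plane}, there are four affinely independent outer slopes. They lie in the essential range of $\nabla u$ and in $\overline B_L$, where $F$ was not modified. It remains to show that two distinct outer slopes $\xi$ and $\eta$ are linked. Fix $v\in\cM$.

Suppose that $N(\xi)=\{0\}$. By Theorem~\ref{thm:contact}, the function $\omega=v-\xi\cdot x$ vanishes for $t\le0$. It solves $\partial_t\omega=\DIV(\bar A\nabla\omega)$ with $\bar A=\int_0^1D^2F(\xi+s\nabla\omega)\,ds$. Testing with $\omega e^{-|x|}$ gives
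\[
\frac d{dt}\int\omega^2e^{-|x|}\le C\int\omega^2e^{-|x|}.
\]
So $\omega\equiv0$, which is impossible because $v$ is singular at the origin. Hence $N(\xi)$ is nontrivial, and so is $N(\eta)$.

Now let $W=R(\xi)\cap R(\eta)=(N(\xi)+N(\eta))^\perp$. By Theorem~\ref{thm:contact}, $\xi\cdot x=v(x,0)=\eta\cdot x$ for $x\in W$. This means that $\xi-\eta\in N(\xi)+N(\eta)$. Moreover, $W\times(-\infty,0)$ lies in $Z_\xi(v)\cap Z_\eta(v)$, and by (Z2) this intersection contains no regular point. Lemma~\ref{lem:small} gives $\dim W\le n-3$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
Two slopes whose kernels have dimension at most one are never linked. Among four affinely independent, pairwise linked slopes, at least three therefore have kernels of dimension at least two. These three are not collinear, which proves (i). In case (ii) no two slopes are linked. In case (iii) no four degenerate slopes are affinely independent. Under (B), we have $\rank D^2F(\xi)\ge n-1$ for $\xi\ne0$, because $G'(|\xi|)>0$. So (iv) follows from (i).
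\end{proof}

\section{Integrands of corank one give H\"older continuous gradients}\label{sec:holder}

Let $F$ be as in Theorem~\ref{thm:holder}, without the modification of Section~\ref{ssec:norm}. Fix an integer $m$ for which \eqref{eq:type} holds on $\overline B_{L+1}$. We shall apply Corollary~\ref{cor:cont} at every amplitude of the gradient, after rescaling the integrand.

For $|\xi|\le L$ and $h>0$ define
\[
\Phi_\xi(\eta)=F(\xi+\eta)-F(\xi)-\nabla F(\xi)\cdot\eta,\qquad
V(\xi,h)=\{\eta:\ \Phi_\xi(\eta)\le h,\ \Phi_\xi(-\eta)\le h\}.
\]
For $|\eta|\le1$ we have $c|\eta|^m\le\Phi_\xi(\eta)\le C|\eta|^2$. For small $h$, John's theorem therefore provides a symmetric matrix $T=T(\xi,h)$ with
\begin{equation}\label{eq:john}
T\overline B_1\subset V(\xi,h)\subset\sqrt n\,T\overline B_1,\qquad ch^{1/2}I\le T\le Ch^{1/m}I .
\end{equation}
The rescaled integrand is $F_{\xi,h}(\eta):=h^{-1}\Phi_\xi(T\eta)$.

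\begin{lemma}\label{lem:poly}
Let $F_i=F_{\xi_i,h_i}$, where $|\xi_i|\le L$ and $h_i\to0$. A subsequence converges in $C^\infty_{\rm loc}(\R^n)$ to a convex polynomial $F_\infty$ with $\rank D^2F_\infty\ge n-1$. On each fixed ball, $F_\infty$ and all but finitely many terms of this subsequence satisfy \eqref{eq:type} with the exponent $m$ and a common constant.
\end{lemma}

\begin{proof}
By \eqref{eq:john}, the derivatives of $F_i$ of any order $k>m$ are $O(h_i^{k/m-1})$ on bounded sets. So $F_i$ differs from its Taylor polynomial of degree $m$ at the origin by a function that tends to zero in $C^\infty_{\rm loc}$. Since $0\le F_i\le1$ on $B_1$, these polynomials have bounded coefficients. A subsequence of $F_i$ thus converges to a convex polynomial $F_\infty\ge0$ of degree at most $m$. By \eqref{eq:john},
\begin{equation}\label{eq:nondeg}
F_\infty(0)=0,\qquad\max\{F_\infty(\eta),F_\infty(-\eta)\}\ge1\quad\text{for }|\eta|>\sqrt n .
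\end{equation}

We may assume that $\xi_i\to\xi$. There is a hyperplane $H$ such that $D^2F\,b\cdot b\ge c|b|^2$ for $b\in H$, at all points near $\xi$. Write $T_i=T(\xi_i,h_i)$. On bounded sets, for large $i$ and $b\in T_i^{-1}H$, we get
\[
D^2F_i\,b\cdot b\ge ch_i^{-1}|T_ib|^2\ge c|b|^2 .
\]
Hence $\rank D^2F_\infty\ge n-1$.

The polynomial $F_\infty$ is not affine on any line. Otherwise, being nonnegative, it would be constant on that line. By convexity it would also be constant on the parallel line through the origin, contrary to \eqref{eq:nondeg}. By compactness, it follows that
\[
\sum_{k=2}^m|\partial_e^kF_i(\eta)|\ge c
\]
for all unit vectors $e$, all $\eta$ in a fixed ball, and all large $i$, including $i=\infty$. Expand the nonnegative function $s\mapsto\partial_e^2F_i(\eta+se)$ by Taylor's formula, and use the equivalence of norms on polynomials of degree at most $m-2$. For all $d$ below a fixed threshold,
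\[
\int_0^d\partial_e^2F_i(\eta+se)\,ds\ge c\sum_{k=2}^m|\partial_e^kF_i(\eta)|\,d^{k-1}-Cd^m\ge cd^{m-1}.
\]
The integral is nondecreasing in $d$, so \eqref{eq:type} follows.
\end{proof}

\begin{lemma}\label{lem:decay}
There are $h_0,\rho\in(0,1)$ with the following property. Let $|\xi|\le L$ and $h\le h_0$, and let $v$ be a solution in $Q_1$ for the integrand $F_{\xi,h}$, with $|\nabla v|\le1$. Then the essential oscillation of $\nabla v$ on $Q_\rho$ is at most $1/(2\sqrt n)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $v_i$, with $v_i(0)=0$, for sequences $h_i\to0$ and $\rho_i\to0$. Pass to the subsequence of Lemma~\ref{lem:poly}. The normalization of Section~\ref{ssec:norm}, with gradient bound $1$, can be carried out for all large $i$ with the same $\chi_0$, $\phi$, $M$, $\Lambda$ and $m$. By Lemma~\ref{lem:compact}, we may assume that $\nabla v_i\to\nabla v$ in $L^1_{\rm loc}(Q_1)$, where $v$ is a solution for $F_\infty$.

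By Corollary~\ref{cor:cont}(i), $\nabla v$ is continuous. Let $\eta=\nabla v(0)$, and let $\gamma$ be the constant of Proposition~\ref{prop:flat} for $\eta$ and $\delta=1/(4\sqrt n)$. It does not depend on $i$. Choose $r<1$ with $\fint_{Q_r}|\nabla v-\eta|<\gamma$. The same inequality holds for $v_i$ when $i$ is large, and so $|\nabla v_i-\eta|\le\delta$ in $Q_{r/4}$. This is a contradiction once $\rho_i<r/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
By Corollary~\ref{cor:cont}(i), $\nabla u$ is continuous. Decrease $h_0$ so that $T(\xi,h)\le I$ for $h\le h_0$. Let $z_0=(x_0,t_0)$ range over a compact subset of $U$, and put
\[
\xi=\nabla u(z_0),\qquad h_j=2^{-j}h_0,\qquad T_j=T(\xi,h_j),\qquad\theta=\frac{\rho}{2\sqrt n},\qquad\lambda_j=\theta^j\lambda_0 .
\]
A direct computation shows that
\[
u_j(x,t)=\lambda_j^{-1}u\big(x_0+\lambda_jT_j^{-1}x,\ t_0+\lambda_j^2h_j^{-1}t\big)-\xi\cdot T_j^{-1}x
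\]
is a solution for the integrand $F_{\xi,h_j}$. Its gradient equals $T_j^{-1}(\nabla u-\xi)$ at the corresponding point. In particular, $\nabla u_j(0)=0$.

We claim that $|\nabla u_j|\le1$ in $Q_1$ for all $j$. By uniform continuity of $\nabla u$, this holds for $j=0$ if $\lambda_0$ is small, uniformly in $z_0$. Suppose that it holds for $j$. Lemma~\ref{lem:decay} gives $|\nabla u_j|\le1/(2\sqrt n)$ in $Q_\rho$. By convexity, $\frac12V(\xi,h_j)\subset V(\xi,h_{j+1})$. So \eqref{eq:john} shows that $T_{j+1}^{-1}T_j$ and its transpose $T_jT_{j+1}^{-1}$ have norm at most $2\sqrt n$. Now
\[
\nabla u_{j+1}(x,t)=T_{j+1}^{-1}T_j\,\nabla u_j\big(\theta T_jT_{j+1}^{-1}x,\ 2\theta^2t\big),
\]
and the argument on the right lies in $Q_\rho$ when $(x,t)\in Q_1$. This proves the claim for $j+1$.

Since $T_j\le I$ and $h_j\le1$, the region that corresponds to $Q_1$ in the original variables contains $Q_{\lambda_j}(z_0)$. The claim and \eqref{eq:john} therefore give
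\[
|\nabla u-\nabla u(z_0)|\le\|T_j\|\le C2^{-j/m}\quad\text{in }Q_{\theta^j\lambda_0}(z_0).
\]
This is the asserted H\"older continuity, with $\alpha=\log2/(m\log(1/\theta))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDGP24} V.~B\"ogelein, F.~Duzaar, R.~Giova, A.~Passarelli di Napoli, \emph{Gradient regularity for a class of widely degenerate parabolic systems}, SIAM J. Math. Anal. \textbf{56} (2024).

\bibitem{BNW88} J.~Bruna, A.~Nagel, S.~Wainger, \emph{Convex hypersurfaces and Fourier transforms}, Ann. of Math. \textbf{127} (1988), 333--365.

\bibitem{CF14} M.~Colombo, A.~Figalli, \emph{Regularity results for very degenerate elliptic equations}, J. Math. Pures Appl. \textbf{101} (2014), 94--117.

\bibitem{DS10} D.~De Silva, O.~Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. \textbf{151} (2010), 487--532.

\bibitem{DF85} E.~DiBenedetto, A.~Friedman, \emph{H\"older estimates for nonlinear degenerate parabolic systems}, J. Reine Angew. Math. \textbf{357} (1985), 1--22.

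\bibitem{Fu08} H.~Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem{La26} T.~Lacombe, \emph{Average gradient localisation for degenerate elliptic equations in the plane}, arXiv:2601.03078.

\bibitem{LL24} T.~Lacombe, X.~Lamy, \emph{On $C^1$ regularity for degenerate elliptic equations in the plane}, arXiv:2407.00775.

\bibitem{LSU} O.~A.~Ladyzhenskaya, V.~A.~Solonnikov, N.~N.~Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LT26} X.~Lamy, R.~Tione, \emph{Hyperbolic regularization effects for degenerate elliptic equations}, arXiv:2601.04753.

\bibitem{Ll24} B.~Lledos, \emph{Regularity of the stress field for degenerate and/or singular elliptic problems}, Ann. Math. Blaise Pascal \textbf{31} (2024), 83--135.

\bibitem{Mo20} C.~Mooney, \emph{Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No.~74.

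\bibitem{Mo22} C.~Mooney, \emph{Hilbert's 19th problem revisited}, arXiv:2106.02507.

\bibitem{SV10} F.~Santambrogio, V.~Vespri, \emph{Continuity in two dimensions for a very degenerate elliptic equation}, Nonlinear Anal. \textbf{73} (2010), 3832--3841.

\bibitem{StV79} D.~W.~Stroock, S.~R.~S.~Varadhan, \emph{Multidimensional diffusion processes}, Springer, 1979.

\bibitem{Ur68} N.~N.~Ural'tseva, \emph{Degenerate quasilinear elliptic systems}, Zap. Nauchn. Sem. LOMI \textbf{7} (1968), 184--222.

\bibitem{O1} \emph{$C^{1,\alpha}$ regularity for orthotropic equations with different exponents}, preprint (2026), arXiv:2612.31183.

\bibitem{O2} \emph{Gradient continuity and H\"older estimates for degenerate orthotropic equations}, preprint (2026), arXiv:2612.37038.

\end{thebibliography}

\end{document}
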